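# Large Bernoulli components on convex surfaces, and positive Liouville entropy in positive curvature in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$ we construct a closed $C^\infty$ surface of positive curvature in $\mathbb R^3$ whose geodesic flow has two Bernoulli components, exchanged by time reversal, of total Liouville measure greater than $1-\varepsilon$. The same construction gives, for every $n\ge2$, a metric of positive sectional curvature on $S^n$ with positive Liouville entropy.

## 1. Introduction

Let $\lambda$ denote normalized Liouville measure on the unit tangent bundle $SM$. We call a hypersurface *strictly convex* if it is closed and $C^\infty$ and all its principal curvatures are positive.

Knieper and Weiss [KW2] asked whether a positively curved two-sphere can have a geodesic flow that is ergodic, or that has positive Liouville entropy. See also [BM, Question 8.1.1]. The best previous results are the following.

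- Ergodic geodesic flows exist on $S^2$ (Donnay [D]), and Bernoulli ones exist on every $S^n$, $n\geq 2$ (Burns, Gedeon and Ruan [BGR]). These metrics are not positively curved.
- Positive curvature allows positive *topological* entropy [KW1, KW2].
- Katok [K1] constructed reversible *Finsler* metrics near the round $S^2$ with two ergodic components, exchanged by time reversal, of nearly full total measure. They have zero entropy (see [S]). Finsler perturbations of round spheres with positive Liouville entropy were constructed in [BI, BCI].
- Recently Liu, Liu, Ures and Zhang [LLUZ] obtained positive Liouville entropy for Riemannian metrics $C^\infty$-close to the round $S^2$. They realize a Berger–Turaev map [BT] as the return map on a small disc. Their theorem is two-dimensional, and gives no lower bound for the measure of the chaotic set or of an ergodic component.

Two questions remain. Can a positively curved surface have most of its geodesics chaotic, with large ergodic components? Is positive Liouville entropy compatible with positive sectional curvature in dimensions $n\ge3$? We answer both affirmatively.

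**Theorem A.** *For every $\varepsilon>0$ there are a strictly convex surface $M\subset\mathbb R^3$ and an open invariant set $\Lambda\subset SM$ such that:*

1. *the geodesic flow on $\Lambda$ is Bernoulli, and its Lyapunov exponents transverse to the flow are nonzero almost everywhere;*
2. *$\Lambda\cap(-\Lambda)=\emptyset$ and $\lambda(\Lambda\cup-\Lambda)>1-\varepsilon$.*

**Theorem B.** *For every $n\ge2$ there is a strictly convex hypersurface in $\mathbb R^{n+1}$ whose geodesic flow has positive Liouville entropy. In particular, $S^n$ carries a metric of positive sectional curvature with positive Liouville entropy.*

To our knowledge, Theorem A and the cases $n\ge3$ of Theorem B are new.

Theorem A says that unoriented geodesics are ergodic up to $\varepsilon$. Indeed, suppose $f$ is bounded and $f(-v)=f(v)$. Then on a set of measure greater than $1-\varepsilon$ its time average is within $2\varepsilon\sup|f|$ of its space average. We do not obtain full ergodicity, which remains open, and our metrics are not close to the round one.

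**Method.** We use the surgery of Erchenko and Katok [EK] with the sign of the curvature reversed. They alter a constant curvature metric on rotationally symmetric pieces, where the sign of the curvature is a convexity condition on one function. They modify a collar of a closed geodesic, insert flat cones, and concentrate curvature on tiny sets. Such concentration changes the linearized flow greatly and the geometry very little.

We make two such surgeries on the round sphere, about slightly different axes. One piece is a rounded, nearly flat cone with extra curvature concentrated near finitely many parallels. The other is a long cap attached along a collar of the equator. The return map is then a smooth linked twist map, in the spirit of Burton and Easton [BE]. Its two families of invariant circles have tangencies, which obstruct an invariant cone field. The concentrated curvature switches off one of the twists at those tangencies.

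**Quoted results.** Let $F$ be a smooth area-preserving diffeomorphism of an open subset $X$ of a compact surface, with $DF^{\pm1}$ bounded. Let $U\subset X$ be open. Let $Q$ be a continuous field of quadratic forms of signature $(1,1)$ on $U$ such that
$$Q(D_xF^m\xi)>Q(\xi)\qquad\text{whenever } m\ge1,\quad x,F^mx\in U,\quad \xi\ne0. \tag{1}$$

- **(Q1)** $F$ has a positive Lyapunov exponent almost everywhere on $U$ (Wojtkowski [W]).
- **(Q2)** If $F$ extends to a smooth area-preserving diffeomorphism of a closed surface, then every point of $U$ has a neighbourhood contained, mod 0, in one ergodic component (Katok [K2]; see also Burns–Gerber [BG]).

We also use two facts about geodesic flows.

- **(Q3)** An ergodic component of positive measure with nonzero transverse exponents is Bernoulli [K2].
- **(Q4)** The Liouville entropy is the integral of the sum of the positive exponents (Pesin [P]).

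We write $1^\circ=\pi/180$ and $\|x\|=\operatorname{dist}(x,2\pi\mathbb Z)$.

## 2. Convex caps with prescribed twist

We use Abel inversion, as in the theory of Zoll surfaces [B]. For a smooth function $\sigma$ vanishing on a neighbourhood of $(-\infty,0]$, put
$$\mathcal I\sigma(E)=\int_0^E\frac{\sigma(t)\,dt}{\sqrt{E-t}},\qquad 
\mathcal D\sigma(E)=\frac12\int_{-\infty}^E\frac{\sigma(E)-\sigma(t)}{(E-t)^{3/2}}\,dt. \tag{2}$$
Then $\mathcal D\sigma=\mathcal I(\sigma')=(\mathcal I\sigma)'$ and $\mathcal I^2\sigma(E)=\pi\int_0^E\sigma$.

A *profile* is a smooth function $G$ on $(0,1]$ with $G'<0$, $G(1)=1$, and $G(E)=E^{-1/2}$ near $0$. Its *cap*, with axis a unit vector $p\in\mathbb R^{n+1}$, is
$$\{fy+z(f)p:\ y\perp p,\ |y|=1,\ 0\le f\le1\},\qquad z(f)=\int_f^1\sqrt{G(1-t^2)^2-1}\,dt .$$
We have $z',z''<0$ on $(0,1)$. Near $f=0$, the expression $G(1-f^2)^2-1$ is $f^2$ times a smooth positive function of $f^2$. So the cap is smooth and has positive principal curvatures. If $G=E^{-1/2}$ on $(0,\sin^2r_0]$, the cap agrees with the unit hemisphere up to latitude $r_0$.

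The induced metric is $G(1-f^2)^2df^2+f^2dy^2$. A geodesic entering the cap at angle $r\in(0,\pi/2)$ to its boundary stays in a totally geodesic surface of revolution, and has Clairaut constant $\cos r$. It exits after a time $\tau(r)$, having turned about the axis through an angle $\pi+\alpha(r)$. With $E=\sin^2r$, Clairaut's relation gives
$$\tau(r)=\int_0^E\frac{G(t)\,dt}{\sqrt{E-t}},\qquad \pi+\alpha(r)=\cos r\int_0^E\frac{G(t)\,dt}{(1-t)\sqrt{E-t}}. \tag{3}$$
We call $\alpha$ the *twist* of the cap. The hemisphere has $\alpha=0$ and $\tau=\pi$.

**Lemma 1.** *Let $0<r_0<r_2<\pi/2$ and $E_2=\sin^2r_2$. Let $\alpha\ge0$ be smooth on $[0,r_2]$ and zero on $[0,r_0]$. Define its density $\sigma$ by $\alpha'(r)=2\sin r\,\sigma(\sin^2r)$. Suppose that*
$$\mathcal D\sigma(E)<\tfrac\pi2E^{-3/2}\ \text{ on }(0,E_2],\qquad \mathcal I\sigma(E_2)\ge0. \tag{4}$$
*Then some cap, round up to latitude $r_0$, has twist $\alpha$ on $(0,r_2]$. Moreover,*
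$$\tau(r)\ge\pi+\alpha(r)\cos r\quad(r\le r_2),\qquad \sup\tau\le\frac{\pi+\max_{[0,r_2]}\alpha}{\sin r_2}. \tag{5}$$

*Proof.* Put $H=\pi^{-1}\mathcal I\sigma$ and $G=E^{-1/2}+H$. By (4), $G'<0$ and $G(E_2)>1$, so $G$ extends to a profile. Integrating by parts in (3), its twist is
$$2\int_0^EH'(t)\arccos\frac{\cos r}{\sqrt{1-t}}\,dt .$$
The $r$-derivative of this expression is $2\sin r\,\mathcal I(H')(E)=2\sin r\,\sigma(E)$. Hence the twist is $\alpha$.

For $r\le r_2$,
$$\tau(r)=\pi+\int_0^E\sigma=\pi+\alpha(r)\cos r+\int_0^r\alpha(t)\sin t\,dt .$$
This lies between $\pi+\alpha(r)\cos r$ and $\pi+\max\alpha$. Finally, $\tau(r)/\sin r=\int_0^1G(Et)(1-t)^{-1/2}dt$ is decreasing in $r$, which gives the upper bound for $r>r_2$. ∎

## 3. A model

Fix $b=3\pi/5=108^\circ$, and note that $b<2$. On the cylinder with coordinates $(\theta,a)\in(\mathbb R/2\pi\mathbb Z)\times\mathbb R$, consider the curves
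$$\Gamma_j:\ a=m_j+b\cos\theta,\qquad m_{2i}=108^\circ+360^\circ i,\quad m_{2i+1}=318^\circ+360^\circ i .$$
We call $a$ the *level*. Modulo $360^\circ$, the curves cover the ranges of levels $[0^\circ,216^\circ]$ and $[210^\circ,426^\circ]$. Consecutive ranges overlap.

The highest and lowest points of a curve are its *tips*. The tip levels are $0^\circ,66^\circ,210^\circ,216^\circ$ modulo $360^\circ$, all multiples of $6^\circ$.

There are two overlaps $[a_1,a_2]$ modulo $360^\circ$. Define $\phi_0$ and $\phi_1$ by $\cos\phi_0=1-(a_2-a_1)/b$ and $2\cos\phi_1=1+\cos\phi_0$. The table also fixes a constant $c>1/\sin\phi_1$.

| $[a_1,a_2]$ | $\cos\phi_0$ | $\phi_0$ lies in | $2\phi_1$ | $c$ |
|---|---|---|---|---|
| $[210^\circ,216^\circ]$ | $17/18$ | $(19.1^\circ,19.2^\circ)$ | $<28^\circ$ | $4.3$ |
| $[0^\circ,66^\circ]$ | $7/18$ | $(67.11^\circ,67.12^\circ)$ | $<93^\circ$ | $1.4$ |

A tip level contains exactly three points of $\bigcup\Gamma_j$, which we call its *special points*. Their longitudes differ by $180^\circ\pm\phi_0$ or $\pm2\phi_0$. By the table,
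$$\text{these differences are at distance greater than }1^\circ\text{ from }6^\circ\mathbb Z. \tag{6}$$
Away from the tips, let $u=d\theta/da$ denote the slope of $\Gamma_j$.

**Lemma 2.** *Suppose that $a$ is not a tip level, that $k\ge1$, and that $x=(\theta,a)$ and $x'=(\theta+ka,a)$ both lie on $\bigcup\Gamma_j$. Then $k+u(x)-u(x')>0$.*

*Proof.* For $K>1$ put $t_K=\arcsin(1/K)$. For $0<t\le t_K$ we have
$$0<t-K(1-\cos t)\le t_K/2,\qquad K(1-\cos t)\le\tan(t/2). \tag{7}$$
Indeed, the first expression increases from $0$ to $t_K-\tan(t_K/2)$, and $K\le1/\sin t$.

Suppose that $k+u(x)-u(x')\le0$. Then $x\ne x'$.

**Both points on one curve.** Let its range be $[a_-,a_+]$. The longitudes of $x$ and $x'$ must be $\phi$ and $-\phi$, where $0<\phi<\pi$ and
$$ka+2\phi\equiv0\pmod{2\pi},\qquad kb\sin\phi\le2 .$$

Suppose $k=1$. Since $b<2$, the function $a+2\phi$ is strictly decreasing in $a$, with values in $(a_+,a_-+2\pi)$. This interval contains no multiple of $2\pi$, a contradiction.

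Suppose $k\ge2$. Put $K=kb/2$ and $t=\min(\phi,\pi-\phi)\le t_K$. Let $a^*$ be the level of the nearer tip. The congruence becomes $ka^*\pm2(t-K(1-\cos t))\equiv0$. By (7) and convexity of $\arcsin$,
$$0<\|ka^*\|\le t_K\le\tfrac2k\arcsin\tfrac1b<65^\circ/k .$$
But a nonzero value of $\|ka^*\|$ is at least $60^\circ$ for $k=2$, at least $30^\circ$ for $3\le k\le10$, and at least $6^\circ$ for every $k$. This is immediate for $a^*=0^\circ,210^\circ,216^\circ$. For $a^*=66^\circ$ and $k=2,\dots,10$, the values in degrees are $132,162,96,30,36,102,168,126,60$. Again we have a contradiction.

**Points on different curves.** Now $a$ lies in an overlap $(a_1,a_2)$. The longitudes are $\pm\phi$ on the lower curve and $\pi\pm\psi$ on the upper one, where
$$b(1-\cos\phi)=a_2-a,\qquad b(1-\cos\psi)=a-a_1 .$$
For some signs $e_1,e_2$, our assumptions say
$$ka+\pi+e_1\phi+e_2\psi\equiv0,\qquad kb\le\frac{e_1}{\sin\phi}-\frac{e_2}{\sin\psi}. \tag{8}$$

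Since $\cos\phi+\cos\psi=2\cos\phi_1$, concavity gives $\phi+\psi\le2\phi_1$. Hence $\|ka+\pi\|\le2\phi_1$. On $[210^\circ,216^\circ]$ we have $\|ka+\pi\|\ge30^\circ$ for $1\le k\le5$, so there $k\ge6$. On $[0^\circ,66^\circ]$ we have $\|a+\pi\|\ge114^\circ$, so there $k\ge2$. In both cases $K=kb-c$ satisfies $K>2$ and $kb+c\le\frac52K$.

Put $t=\min(\phi,\psi)$ and $t'=\max(\phi,\psi)\ge\phi_1$. By (8), $t\le t_K$. Also $\cos t'-\cos\phi_0=1-\cos t$, so
$$0\le\phi_0-t'\le c(1-\cos t).$$

If $t=\phi$, then (8) forces $e_1=1$, and we put $a^*=a_2$. Otherwise it forces $e_2=-1$, and we put $a^*=a_1$. In either case the congruence in (8) gives, for suitable signs,
$$\|ka^*+\pi\pm\phi_0\|\le|R|,\qquad R=t-kb(1-\cos t)\pm(\phi_0-t').$$
By (7), $R\le t_K/2$ and $R\ge t-\frac52\tan(t/2)\ge-t/2$. Therefore
$$\|ka^*+\pi\pm\phi_0\|\le t_K/2. \tag{9}$$

For the overlap $[210^\circ,216^\circ]$ we have $K>7$, so $t_K/2<5^\circ$. But $ka^*+\pi$ is a multiple of $30^\circ$ or of $36^\circ$, so the left side of (9) exceeds $10^\circ$.

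For the overlap $[0^\circ,66^\circ]$ we have $K\ge k(b-0.7)$, so
$$t_K/2\le\tfrac1k\arcsin\tfrac1{2b-1.4}<25^\circ/k .$$
If $a^*=0$, the left side of (9) exceeds $112^\circ$. If $a^*=66^\circ$, it equals $\|66^\circ i+180^\circ\pm(\phi_0-66^\circ)\|$ with $i=k\pm1$. The number $\|66^\circ i+180^\circ\|$ is a multiple of $6^\circ$. It is nonzero for $1\le i<30$, and its values in degrees for $i=1,\dots,6$ are $114,48,18,84,150,144$. So the left side of (9) exceeds $16^\circ$ for $2\le k\le5$, exceeds $4.8^\circ$ for $6\le k\le22$, and exceeds $1.11^\circ$ for $k\ge23$. Each case contradicts (9). ∎

## 4. The hypersurface

We choose parameters in the order
$$\eta,\quad\gamma,\quad s,\quad w,\quad 1/N,$$
each sufficiently small in terms of the preceding ones, with $N$ an integer. In particular $\eta<1/10$ and $\gamma<\eta/10$. Put $r_1=\eta$, $r_2=\pi/2-\eta$ and $E_i=\sin^2r_i$. The number $\gamma$ will be the angle between the two axes.

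### 4.1. A nearly flat cone

If $\sigma=E^{-1/2}\Psi$, then $\mathcal I\sigma(E)=\int_0^1\Psi(Et)(t(1-t))^{-1/2}dt$. Hence
$$\mathcal D\sigma(E)=\frac1E\int_0^E\Psi'(t)\sqrt{\frac t{E-t}}\,dt. \tag{10}$$
The flat cone tangent to the sphere at height $\gamma$ corresponds to $\Psi_*(E)=\gamma^{-1}\sqrt{1-\gamma^2/E}$ for $E\ge\gamma^2$, extended by zero. For $\Psi_*$ and $E>\gamma^2$, the right side of (10) is
$$\frac{\gamma}{2E}\int_{\gamma^2}^E\frac{dt}{t\sqrt{(t-\gamma^2)(E-t)}}=\frac\pi2E^{-3/2}.$$

Since $b<2$, we can fix $\zeta\in C_c^\infty(1,\infty)$ with $0\le\zeta<1$ and $\int_1^\infty\zeta(t)\,d\sqrt{1-1/t}=b/2$. Define
$$\Psi(E)=\int_0^E\zeta(t/\gamma^2)\Psi_*'(t)\,dt,\qquad \sigma_0=E^{-1/2}\Psi .$$
By (10), $\sigma_0$ satisfies (4). The corresponding twist $\alpha_0$ vanishes for $\sin r\le\gamma$. For small $\gamma$ it satisfies $\alpha_0'=b/\gamma$ on $[r_1,r_2]$.

On $[r_1,r_2]$ we use the affine coordinate $a=\alpha_0(r)$, again called the level. Let $\mathcal J$ be the set of $j$ for which $m_j=\alpha_0(\rho_j)$ with $\rho_j\in[r_1+3\gamma,r_2-3\gamma]$. The set
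$$\mathcal R=\bigcup_{j\in\mathcal J}[m_j-b,m_j+b]$$
is an interval. It contains the levels of all $r\in[r_1+4\gamma,r_2-4\gamma]$. We call the tip levels in $\mathcal R$ *marked*.

### 4.2. Concentrating curvature

**Lemma 3.** *For small $s>0$ there is a twist $\alpha$ satisfying the hypotheses of Lemma 1, equal to $\alpha_0$ on $[0,r_1]$, with the following properties as a function of the level.*

1. *Each marked level $a^*$ is interior to a closed interval, its* plateau, *on which $\alpha\equiv a^*$. Off the plateaus, $\alpha_a=d\alpha/da>0$.*
2. *On $|a-a^*|\le1^\circ$, the function $\alpha_a$ is nonincreasing to the left of $a^*$ and nondecreasing to the right.*
3. *As $s\to0$, the plateaus shrink to points and $\alpha\to a$ uniformly. Also $\alpha_a\to1$ uniformly outside any neighbourhood of the marked levels.*

*Proof.* Let $g_0(t)=1$ for $t\le0$ and $g_0(t)=1-t^{-1/2}$ for $t>0$. For $t>0$,
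$$\int_{-\infty}^t\frac{g_0(t)-g_0(y)}{(t-y)^{3/2}}\,dy=0, \tag{11}$$
because the ranges $y<0$ and $y>0$ contribute $-2/t$ and $2/t$.

Let $\chi$ be smooth and convex, zero on $(-\infty,0]$ and positive on $(0,1]$, with $\chi(1)=1$. Choose a smooth function $g$ that equals $1$ for $t\le0$, is positive and nonincreasing on $[0,\frac13)$, vanishes on $[\frac13,1]$, and equals $\chi\circ g_0$ for $t\ge1$. Then $g\ge\chi\circ g_0$ everywhere.

We claim that $\mathcal Dg\le0$, with $\mathcal D$ defined by (2). For $t\le1$ this follows from monotonicity. For $t>1$ it follows from (11) and the convexity inequality (as in [CC])
$$g(t)-g(y)\le\chi(g_0(t))-\chi(g_0(y))\le\chi'(g_0(t))\,(g_0(t)-g_0(y)).$$

Let $E^*$ correspond to a marked level $a^*$, and put $v_s(E)=1-g(\frac12+(E-E^*)/s)$. Then $\mathcal Dv_s\ge0$, and $v_s\to0$ in $L^3[0,1]$. Let $h$ be $\sigma_0$ times a cutoff, with values in $[0,1]$, that equals $1$ on $|a-a^*|\le1^\circ$ and is supported in $|a-a^*|<2^\circ$. Then
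$$\mathcal D(hv_s)(E)=h(E)\,\mathcal Dv_s(E)+\frac12\int_0^E\frac{h(E)-h(t)}{(E-t)^{3/2}}\,v_s(t)\,dt .$$
The first term is nonnegative. The second tends to zero uniformly, by Hölder's inequality.

Subtract $hv_s$ from $\sigma_0$ for each marked level. Then add multiples of fixed bump functions supported in the intervals $(a^*-3^\circ,a^*-2^\circ)$, chosen successively so that $\alpha(a^*)=a^*$. Their coefficients tend to zero with $s$.

The resulting density satisfies $\sigma\ge0$ and $\mathcal D\sigma\le\mathcal D\sigma_0+o(1)$. So (4) holds for small $s$. On $|a-a^*|\le1^\circ$ we have $\alpha_a=g(\frac12+(E-E^*)/s)$, and properties 1–3 follow. ∎

### 4.3. The long cap

Fix a smooth function $B$ with $B=0$ on $(-\infty,0]$, $B(1-t)=1-B(t)$, $B'>0$ on $(0,1)$, and $B'$ nondecreasing on $[0,\frac12]$. Then $\min(B,1-B)\le B'$. On $[r_1,r_2]$ define
$$\beta(\rho)=2\pi N-2\pi\sum_{j\in\mathcal J}B\Big(\frac{\rho-\rho_j}w\Big).$$
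For small $w$ the intervals $(\rho_j,\rho_j+w)$ are disjoint. Off them, $\beta\in2\pi\mathbb Z$ and $\beta'=0$. On them,
$$\beta'<0,\qquad\|\beta\|\le w|\beta'|. \tag{12}$$

**Lemma 4.** *For large $N$, the function $\beta$ extends to a twist on $[0,r_2]$ that satisfies the hypotheses of Lemma 1 and $0\le\beta\le2\pi N$.*

*Proof.* The density of $\beta$ on $[E_1,E_2]$ is a function $\sigma_1\in C_c^\infty(E_1,E_2)$ that does not depend on $N$. Add to it $\sigma_N(E)=\omega(\log E)/E$, where $\omega\ge0$ is smooth and compactly supported in $(-\infty,\log E_1)$, with $\|\omega\|_{C^1}\le c_0$. For any $c_0>0$, a long enough support allows
$$\int\sigma_N(E)(1-E)^{-1/2}dE=2\pi N.$$
This is the condition $\beta(r_1)=2\pi N$.

Split the integral for $\mathcal D$ in (2) at $E/2$. Using $\sigma_N\ge0$ on the first part and the bound on $\sigma_N'$ on the second, we get $\mathcal D\sigma_N\le Cc_0E^{-3/2}$ with $C$ absolute. For small $c_0$ this gives the first inequality of (4) on $(0,E_1]$.

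On $[E_1,E_2]$ we have $\mathcal D\sigma_N\le-\frac12\int\sigma_N$ and $\mathcal I\sigma_N\ge\int\sigma_N$. Since $\int\sigma_N\ge2\pi N\cos r_1$, these terms dominate the contributions of $\sigma_1$ for large $N$. ∎

### 4.4. Gluing

Choose orthonormal vectors $p,\hat p\in\mathbb R^{n+1}$, and put
$$q=p\cos\gamma+\hat p\sin\gamma,\qquad\hat q=-p\sin\gamma+\hat p\cos\gamma .$$
Since $\gamma>\sin\gamma$, the region $\{x\cdot p\ge\gamma\}$ of the unit sphere lies inside $\{x\cdot q>0\}$. Replace this region by the corresponding part of the cap with axis $p$ and twist $\alpha$. Replace the hemisphere $\{x\cdot q\le0\}$ by the cap with axis $-q$ and twist $\beta$.

The result $M$ is a smoothly immersed sphere with positive principal curvatures. By Hadamard's theorem it is embedded and bounds a convex body. It is round near the equator $S^n\cap q^\perp$.

## 5. The return map

Let $\mathcal G$ be the space of oriented great circles of $S^n$, with its invariant probability measure $\nu$. For $L\in\mathcal G$, let $r,\rho\in[0,\pi/2]$ be the inclinations of $L$ to $p^\perp$ and $q^\perp$. If $0<r<\pi/2$, the plane of $L$ has a unique oriented basis
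$$(\cos r\;y+\sin r\;p,\ \ y'),\qquad y,y'\in p^\perp\ \text{orthonormal}. \tag{13}$$

A geodesic that enters the first cap along $L$ leaves it along a circle $TL$. This circle is obtained by rotating the pair $(y,y')$ in its own plane through the angle $\alpha(r)$. The second cap defines a map $S$ in the same way, with $q,\rho,\beta$ in place of $p,r,\alpha$. Each map is the identity at small inclinations and is a Poincaré map between transversal sections at positive inclinations. Hence $T$ and $S$ are smooth $\nu$-preserving diffeomorphisms of $\mathcal G$.

Let $\Sigma\subset SM$ be the set of unit vectors on the equator that point towards the side of $q$. We identify $\Sigma$ with $\{\rho>0\}\subset\mathcal G$. Every geodesic not contained in the equator meets $\Sigma$, and the return map is
$$F=S\circ T .$$
Indeed, a great circle meets the convex region $\{x\cdot p\ge\gamma\}$ in at most one arc. A geodesic leaving that region therefore reaches the equator before it can re-enter. The Liouville measure is proportional to $d\nu\,dt$.

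Let $\tau_p,\tau_q$ be the travel times (3) of the two caps. The return time $\tau_\Sigma$ satisfies
$$|\tau_\Sigma(L)-\tau_p(r(L))-\tau_q(\rho(TL))|\le\pi. \tag{14}$$
To see this when $L$ meets the modified region, note that the time spent on the side of $q$ is $t_1+t_2+\tau_p-\pi$. Here $t_1\in(0,\pi)$ is the length of the arc of $L$ from the equator to its point nearest $p$, and $t_2\in(0,\pi)$ is the length of the corresponding outgoing arc of $TL$. If $L$ misses the region, that time is $\pi=\tau_p$.

**Reduction to an annulus.** Define $\kappa\geq0$, $\theta$ and $\mu$ by
$$\hat p\cdot y=-\kappa\cos\theta,\qquad\hat p\cdot y'=\kappa\sin\theta,\qquad\mu=\cos r\sqrt{1-\kappa^2}.$$
Define $\vartheta$ in the same way as $\theta$, using $(q,\hat q)$. The number $\mu$ is the area of the projection of a unit square in the plane of $L$ to $\{p,q\}^\perp$. It is therefore the same for both axes. Both maps preserve $\mu$, and
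$$T(r,\theta)=(r,\theta+\alpha(r)),\qquad S(\rho,\vartheta)=(\rho,\vartheta+\beta(\rho)). \tag{15}$$

The inner products of $p,\hat p$ with the basis (13) form the matrix
$$\begin{pmatrix}\sin r&0\\-\kappa\cos r\cos\theta&\kappa\sin\theta\end{pmatrix},\qquad\kappa=\sqrt{1-\mu^2/\cos^2r}.$$
The corresponding matrix for $q,\hat q$ is obtained by rotating the rows through $\gamma$, and then rotating the columns so that the first row becomes $(\sin\rho,0)$. Thus, for small $\mu$, the pair $(\rho,\vartheta)$ is a second coordinate system on the annulus
$$\mathbb A=\{(r,\theta):r_1\le r\le r_2\}.$$
It depends smoothly on $\mu$, including at $\mu=0$, and does not depend on $n$.

If $n=2$, then $\mu=0$. In this case we identify $L$ with its unit normal and regard $\mathbb A$ as a subset of the hemisphere $L\cdot p>0$. The two coordinate systems are then polar coordinates about $p$ and $q$, and
$$\cos\rho=\cos r\cos\gamma+\sin r\sin\gamma\cos\theta. \tag{16}$$

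If $n\ge3$, then under $\nu$ the variables $\sin^2r$, $\kappa^2$ and $\theta$ are independent. Their laws are $\mathrm{Beta}(1,\frac{n-1}2)$, $\mathrm{Beta}(1,\frac{n-2}2)$ and uniform. So $\nu$ projects to a constant multiple of
$$\mu^{n-3}\sin r\,dr\,d\theta\,d\mu. \tag{17}$$
The same formula holds in the coordinates $(\rho,\vartheta,\mu)$. Consequently, for every small $\mu\ge0$,
$$\Omega:=\sin r\,dr\wedge d\theta=\sin\rho\,d\rho\wedge d\vartheta. \tag{18}$$
The signs agree by continuity from $\mu=0$.

## 6. The invariant quadratic form

Fix $\mu\in[0,w]$. All estimates in this section are uniform in $\mu$ and independent of $N$. In $\mathbb A$ define
$$A_j=\{\rho_j<\rho<\rho_j+w\},\qquad A=\bigcup_{j\in\mathcal J}A_j,\qquad U=\{x\in A:\ a(x)\text{ lies in no plateau}\}.$$
Let $X$ be the union of the $r$-circles that meet $A$. On $X$ we have $\rho\in(r_1,r_2)$. So at points of $X\setminus A$, both $S$ and $DS$ are the identity. The open set $X$ is invariant under $T$ and $S$.

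**The shape of $A$.** Let $C_j$ be the circle $\rho=\rho_j$ for $\mu=0$. By (16), it is a graph $r=\rho_j+\gamma\cos\theta+O(\gamma^2)$, where the error is measured in $C^2$. This graph is even in $\theta$, and takes the exact values $\rho_j\pm\gamma$ at $\theta=0,\pi$. Hence, in the coordinates $(\theta,a)$, the curve $C_j$ has *exactly the same tips* as $\Gamma_j$, and is $O(\gamma)$-close to $\Gamma_j$ in $C^2$, uniformly in $j$. Every $\rho$-circle in $A_j$ is $O(w)$-close to $C_j$ in $C^2$.

The tips lie in the interiors of plateaus. So, for small $w$, the set $U$ lies in a compact set independent of $w$ on which $da\wedge d\rho\neq0$. On $U$ define
$$u=\frac{d\theta}{da}\ \text{ along }\rho\text{-circles},\qquad v=\frac{d\vartheta}{d\rho}\ \text{ along }r\text{-circles}.$$
There is a constant $C_1$, independent of $w$, with the following property.

- **(G1)** On $U$, the functions $u$ and $v$ are $C_1$-Lipschitz in either coordinate system. Every $r$-circle outside the plateaus meets $A$ in arcs of angular length at most $C_1w$, one near each of its intersection points with $\bigcup C_j$.

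There is also an absolute constant $\delta>0$, with $2\sqrt\delta<0.5^\circ$, for which the following holds when $\gamma,s,w$ are small. Here $a^*$ is a marked level and $\Delta=|a-a^*|$.

- **(G2)** A point of $A$ with $\Delta\le\delta$ has longitude within $0.1^\circ$ of a special point of level $a^*$. If the point belongs to $U$, then $|u|\le\Delta^{-1/2}$. If in addition the special point is the tip, at angular distance $t$, then $|u|\le\frac34t/\Delta$.

The first assertion follows by continuity from the model. For the others, write $C_j$ as a graph $a(\theta)$. Near its tip, $0.9b\le|a''(\theta)|\le1.1b$, so $|u|\le1/(0.9bt)$ and $\Delta\le0.55bt^2$. Near the other special points, $|u|<2$. These estimates give (G2) on $C_j$ with room to spare. They extend to $U$ for small $w$, because off the plateaus $\Delta$ has a positive lower bound independent of $w$.

We take $s$ so small that the plateaus lie in $\Delta<\delta$.

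**Lemma 5.** *For suitable $\gamma,s,w$, the following hold for all $k\ge1$.*

1. *If $x$ and $T^kx$ lie in $A\setminus U$, then $T^kx=x$ and $D_xT^k=\mathrm{Id}$.*
2. *If $x$ and $x'=T^kx$ lie in $U$, then $k\alpha_a+u(x)-u(x')>0$.*
3. *If $x$ and $x'=S^kx$ lie in $U$, then $k\beta'+v(x)-v(x')<0$.*

*Proof.* We begin with an observation. Suppose that $x,T^kx\in A$, that $\Delta\le\delta$, and that $k|\alpha-a^*|\le0.5^\circ$. By (G2), the longitudes of the two nearby special points differ by $ka^*\in6^\circ\mathbb Z$, up to an error of at most $0.7^\circ$. By (6),
$$\text{the two special points coincide, and }ka^*\equiv0\pmod{2\pi}. \tag{19}$$
On a plateau, $\alpha=a^*$ and $\alpha_a=0$. So (19) proves part 1.

For part 2 we distinguish four cases.

*(a) The level is at distance at least $\delta$ from all tip levels.* At such levels the slopes of the model curves are bounded. There is an $\epsilon_0>0$ such that the desired inequality holds whenever $|\alpha-a|\le\epsilon_0$, $|\alpha_a-1|\le\epsilon_0$, and the longitudes and slopes of $x,x'$ are within $\epsilon_0$ of those of model points on the same level. Otherwise there would be counterexamples with $\epsilon_0\to0$. Their values of $k$ would be bounded, and a subsequential limit, with $a$ taken modulo $2\pi$, would contradict Lemma 2. The required closeness holds for small $\gamma,s,w$.

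In the remaining cases $\Delta<\delta$ for a marked level $a^*$. Lemma 3(2) gives
$$|\alpha-a^*|\le\Delta'\alpha_a\le\Delta\,\alpha_a, \tag{20}$$
where $\Delta'$ is the distance from $a$ to the plateau.

*(b) $k|\alpha-a^*|>0.5^\circ$.* By (20) and (G2),
$$k\alpha_a>0.5^\circ/\Delta>2\Delta^{-1/2}\ge|u(x)|+|u(x')|.$$

If (b) fails, then (19) applies, and the angular distance between $x$ and $x'$ is $k|\alpha-a^*|$. Two possibilities remain.

*(c) The points lie on opposite sides of a tip,* at angular distances $t$ and $t'$ from it. Then
$$|u(x)|+|u(x')|\le\frac34\,\frac{t+t'}\Delta=\frac34\,\frac{k|\alpha-a^*|}\Delta\le\frac34k\alpha_a .$$

*(d) The points lie on the same arc in (G1).* Then $|\alpha-a^*|\le C_1w$. Since $\alpha$ was fixed before $w$ and is strictly increasing off the plateaus, this forces $C_1\Delta'<1$ for small $w$. Hence
$$|u(x)-u(x')|\le C_1k|\alpha-a^*|\le C_1\Delta'k\alpha_a<k\alpha_a .$$
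This proves part 2.

For part 3, (G1) and (12) give $|v(x)-v(x')|\le C_1\|k\beta\|\le C_1kw|\beta'|$. It suffices to take $C_1w<1$. ∎

On $U$ write $\Omega=\varpi\,da\wedge d\rho$, and define the quadratic form $Q=\varpi\,da\,d\rho$. It is continuous and has signature $(1,1)$. By (18),
$$Q=\frac\gamma b\sin r\;da\,(d\theta-u\,da)=-\sin\rho\;d\rho\,(d\vartheta-v\,d\rho). \tag{21}$$

**Proposition 6.** *The form $Q$ satisfies (1) for $F=S\circ T$. Moreover, the open set $\hat U=\bigcup_{m\in\mathbb Z}F^mU$ contains $T^iU$ and $S^iU$ for all $i\ge0$.*

*Proof.* Every orbit of a circle rotation is recurrent in both time directions. So the first return maps $T_U$ and $S_U$ of $T$ and $S$ to $U$ are bijections of $U$. Let $x\in U$, and write $y=T_Ux=T^kx$ and $z=S_Uy=S^ly$.

The $F$-orbit of $x$ passes through $Tx,\dots,T^{k-1}x$, which lie outside $A$, and then reaches $Sy\in A$. Suppose $Sy\notin U$. By Lemma 5(1), the $T$-orbit of $Sy$ next meets $A$ at $Sy$ itself, with derivative the identity. So the next visit of the $F$-orbit to $A$ is at $S^2y$.

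Continuing in this way, the orbit visits $Sy,\dots,S^ly$. Its first return to $U$ is $z$, and the derivative of this return is $D_yS^l\,D_xT^k$. Since $T_U$ is onto, this description also proves the assertion about $\hat U$.

Let $\xi$ be a tangent vector at $x$, and put $\xi'=DT^k\xi$ and $\xi''=DS^l\xi'$. By (15) and (21),
$$Q(\xi')-Q(\xi)=\frac\gamma b\sin r\,\big(k\alpha_a+u(x)-u(y)\big)\,da(\xi')^2,$$
$$Q(\xi'')-Q(\xi')=-\sin\rho\,\big(l\beta'+v(y)-v(z)\big)\,d\rho(\xi')^2,$$
where $r$ and $\rho$ are evaluated at $y$. Both coefficients are positive by Lemma 5. The forms $da$ and $d\rho$ are independent at $y$. Hence $Q(\xi'')>Q(\xi)$ for $\xi\neq0$, and (1) follows by iteration. ∎

## 7. Proofs of the theorems

The return time is bounded, and the orbits considered below stay in a compact part of $\Sigma$. So a positive exponent for $F$ gives a positive exponent for the geodesic flow.

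**Proof of Theorem A.** Let $n=2$, and let $\Lambda$ be the union of the flow orbits through $\hat U\subset\Sigma$. It is open and invariant. By Proposition 6, (Q1) and preservation of area, its transverse exponents are nonzero almost everywhere.

The set $X$ is invariant under $T$ and $S$. So every crossing of the equator by an orbit in $\Lambda$ has $L\cdot q>0$. The reversed orbits have $L\cdot q<0$. Hence $\Lambda\cap(-\Lambda)=\emptyset$.

*Ergodicity.* Let $Y\subset\mathbb A$ be the set of points whose level lies in $\mathcal R$ but in no plateau. Let $W$ be the union of the $r$-circles in $Y$ on which $T$ is an irrational rotation and the $\rho$-circles in $A$ on which $S$ is an irrational rotation. Each of these circles meets the open set $U$. By Proposition 6, $W\subset\hat U$. Since $\alpha_a>0$ on $Y$ and $\beta'<0$ on $A$, the set $W$ has full measure in $Y\cup A$.

Every $\rho$-circle in $A_j$ meets every $r$-circle of $Y$ whose level lies in the range of $\Gamma_j$. Consecutive ranges share an interval of non-plateau levels. Therefore $W$ is connected.

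By (Q2), an $F$-invariant measurable function agrees almost everywhere on $\hat U$ with a locally constant function. That function is constant on $W$, hence on $U$, and hence on $\hat U$. Thus $F$ is ergodic on $\hat U$, and the flow is ergodic on $\Lambda$. By (Q3) it is Bernoulli.

*Measure.* The intersection of $\Lambda\cup-\Lambda$ with $\Sigma$ is $\hat U\cup(-T\hat U)$. It contains $Y\cup-Y$ up to a null set. Since $Y$ contains $\{r_1+4\gamma\le r\le r_2-4\gamma\}$ apart from the plateaus, for small $s$ we have
$$\nu\big(\mathcal G\setminus(Y\cup-Y)\big)\le C\eta .$$
Here and below, $C$ denotes an absolute constant.

It remains to compare $\nu$ with Liouville measure. On $[0,r_2]$ we have $\alpha\le3/\gamma$ and $\beta\le2\pi N$. So (5) and (14) give
$$\sup\tau_\Sigma\le C(\gamma^{-1}+N).$$
On the set $\{\pi/4\le r\le\pi/3\}$ we have $\alpha\ge1/\gamma$. If $N\ge2|\mathcal J|$, we also have $\beta(\rho(TL))\ge\pi N$ there. By (5) and (14), $\tau_\Sigma\ge\frac12\gamma^{-1}+N$ on this set. Hence $\sup\tau_\Sigma\le C\int\tau_\Sigma\,d\nu$, and
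$$1-\lambda(\Lambda\cup-\Lambda)\le\frac{\sup\tau_\Sigma}{\int\tau_\Sigma\,d\nu}\;\nu\big(\mathcal G\setminus(Y\cup-Y)\big)\le C\eta .$$
Choosing $\eta<\varepsilon/C$ completes the proof. ∎

**Proof of Theorem B.** For $n=2$, apply Theorem A and (Q4).

Let $n\ge3$, and write $U_\mu$ and $X_\mu$ to show the dependence on $\mu$. For every $\mu\in(w/2,w)$, Proposition 6 and (Q1) give a positive exponent for the reduced map at almost every point of $U_\mu$.

Consider the $F$-invariant set $\{L\in\Sigma:\ w/2<\mu<w,\ (r,\theta)\in X_\mu\}$. On it, $\kappa$ stays away from $0$ and $1$. So $L\mapsto(r,\theta,\mu)$ is a submersion with bounded derivative, and it intertwines $F$ with the reduced maps. A tangent vector that grows exponentially under a reduced map therefore lifts to one that grows exponentially under $F$.

By (17) and Fubini's theorem, $F$ has a positive exponent on a set of positive $\nu$-measure. Hence the geodesic flow has a positive exponent on a set of positive Liouville measure. By (Q4) its Liouville entropy is positive. The sectional curvatures of $M$ are positive by the Gauss equation. ∎
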